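\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb R}
\newcommand\bZ{\mathbb Z}
\newcommand\bH{\mathbb H}
\newcommand\bM{\mathbf M}
\newcommand\cR{\mathcal R}
\newcommand\cD{\mathcal D}
\newcommand\PGL{\mathsf{PGL}}
\newcommand\SO{\mathsf{SO}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\eps{\epsilon}

\begin{document}

\title[Ends that are not generalized cusps]{Properly convex real projective manifolds of finite volume whose ends are not generalized cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ends of a strictly convex real projective manifold of finite volume are hyperbolic cusps. Without strict convexity one also meets generalized cusps, whose groups are virtually nilpotent. We show that these do not exhaust the ends of finite volume, even when the holonomy is Zariski dense. In each dimension $n\ge5$ we construct such a manifold whose ends are radial, with cross-sections $N\times T^2$ for closed hyperbolic $(n-3)$-manifolds $N$. In each dimension $n\ge 7$ we construct one with an end whose own holonomy group is Zariski dense, so that the end is neither radial nor totally geodesic. The examples are glued from compact arithmetic hyperbolic manifolds with corners, by bending along walls that cross in codimension three.
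\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preliminary definitions.}

\subsubsection{Properly convex manifolds.}
An open set $\Omega\subset\bR P^n$ is \emph{properly convex} if it is bounded and convex in some affine chart. A \emph{properly convex manifold} is a quotient $M=\Omega/\Gamma$ by a torsion-free discrete subgroup $\Gamma\subset\PGL(n+1,\bR)$, called the \emph{holonomy group}. The Hilbert metric of $\Omega$ descends to $M$, and \emph{volume} means its Busemann volume.

\subsubsection{Ends.}
We call $M$ \emph{tame} if it is homeomorphic to the interior of a compact manifold. Each end then has a collar neighborhood, and the image in $\Gamma$ of the fundamental group of the collar is the \emph{end holonomy group}. The following kinds of ends are studied in \cite{ChoiII,ChoiEnds,CLT2}.
\begin{description}
\item[Radial ends] A lift of some neighborhood of the end is foliated by segments ending at one point, and the end holonomy group fixes this point. The end is \emph{NPCC} if the convex domain formed by the directions of the segments is neither properly convex nor a complete affine space.
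\item[Totally geodesic ends] The end is compactified by a totally geodesic hypersurface. The end holonomy group then preserves a hyperplane.
\item[Generalized cusps] The end has a convex neighborhood with compact strictly convex boundary and virtually nilpotent fundamental group.
\end{description}

\subsection{The known ends of finite volume.}
A properly convex surface of finite area has only hyperbolic cusps, by Marquis \cite{Marquis}. Cooper, Long and Tillmann \cite{CLT1} proved the same for strictly convex manifolds of finite volume in every dimension.

Two theories of ends go beyond strict convexity. Choi \cite{ChoiII,ChoiEnds} classifies radial and totally geodesic ends under conditions on eigenvalues, and he allows large end groups. Cooper, Long and Tillmann \cite{CLT2} work with generalized cusps, which were classified by Ballas, Cooper and Leitner \cite{BCL}. Manifolds of finite volume with non-hyperbolic generalized cusps were built by Ballas \cite{Ballas}, Ballas and Marquis \cite{BM}, and Bobb \cite{Bobb}. Fl\'echelles and Hwang \cite{FH} determined the projective reflection groups of finite covolume, and their ends have virtually abelian groups.

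Larger end groups do occur for lattices acting on symmetric domains, such as $\mathsf{SL}(3,\bZ)$ (see \cite{CLT1}), and on joins of domains. As far as we know, these have been the only sources of such ends in finite volume. One could therefore hope that in all other cases the ends are generalized cusps, or at least radial or totally geodesic. We show that both statements are false.

\subsection{Main results.}
Our holonomy groups are Zariski dense in $\PGL(n+1,\bR)$. This forces the automorphism group of $\Omega$ to be discrete, so $\Omega$ is neither symmetric nor a join.

\begin{theorem}[Non-amenable ends]\label{thm-A}
For every $n\ge5$ there is a non-compact tame properly convex $n$-manifold $M$ of finite volume with Zariski dense holonomy group, each of whose ends has the following properties.
\begin{itemize}
\item It has a neighborhood homeomorphic to $N\times T^2\times\bR$, where $N$ is a closed hyperbolic $(n-3)$-manifold.
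\item Its holonomy group is isomorphic to $\pi_1(N)\times\bZ^2$. In particular, it is not a generalized cusp.
\item It is an NPCC radial end. A neighborhood is covered by the affine domain
\begin{equation}\label{eqn-model}
\{(t,u,w)\in\bR\times\bR\times C \mid t>u^2/2-\kappa^{-1}\log Q(w)\},
\end{equation}
where $\kappa>0$ and $C\subset\bR^{n-2}$ is a component of the positive cone of a quadratic form $Q$ of signature $(1,n-3)$.
\end{itemize}
\end{theorem}

These ends have the shape of the quasi-joined ends that appear in Choi's treatment of the NPCC case \cite{ChoiEnds}. So that part of his classification is needed already for manifolds of finite volume. The next theorem shows that finite volume also produces ends outside his classification.

\begin{theorem}[Zariski dense ends]\label{thm-B}
Let $k\ge2$ and $n\ge3k+1$. There is a tame properly convex $n$-manifold of finite volume with an end whose holonomy group
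\begin{itemize}
\item is Zariski dense in $\PGL(n+1,\bR)$, and
\item contains $\pi_1(N)\times\bZ^{2k}$ for a closed hyperbolic $(n-3k)$-manifold $N$.
\end{itemize}
This end is neither radial nor totally geodesic.
\end{theorem}

We do not classify the ends of finite volume. We also do not know whether an end that is not a generalized cusp can occur with Zariski dense holonomy in dimension four.

\subsection{The construction.}
We glue copies of a compact hyperbolic manifold with corners and bend along the facets, in the sense of Johnson and Millson \cite{JM}. Arithmetic pieces of this kind go back to Gromov and Thurston \cite{GT} and to Charney and Davis \cite{CD}. Kapovich \cite{Kap} used bending to close up a cone angle along a stratum of codimension two. Blayac and Viaggi \cite{BV} used it to open such a stratum into a totally geodesic boundary component, and then doubled. We use both ideas.

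The new step takes place in codimension three, where the holonomy around a stratum has room for a Jordan block of size three. Our strata have the reflection group $A_3$ as local model. We put eight pieces, instead of six, around each dihedral angle $\pi/3$, and we restore a smooth projective structure there by bending. The link of a codimension three stratum then changes from a sphere to a torus. For one value of the bending parameters, deleting the stratum leaves an end of finite volume.

\subsection{Outline.}
In Section \ref{sec-prelim} we collect standard facts. In Section \ref{sec-chamber} we construct the hyperbolic piece and label its facets by $\bZ/8$. In Section \ref{sec-glue} we glue the pieces and determine the links. In Section \ref{sec-convex} we prove that the result is properly convex. In Section \ref{sec-ends} we bound the volume and prove Theorems \ref{thm-A} and \ref{thm-B}. Appendix \ref{app-poly} contains a lemma on hyperbolic polyhedra, and Appendix \ref{app-Koszul} a form of Koszul's convexity criterion.

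\section{Preliminaries}\label{sec-prelim}

We fix notation and state the results that we quote.

\subsection{Hyperbolic space.}
On $V=\bR^{n+1}$ put
\[\la x,x\ra=x_1^2+\dots+x_n^2-\sqrt2\,x_0^2,\qquad Q(x)=-\la x,x\ra,\qquad \phi_0=-\tfrac12\log Q.\]
The future cone $\{Q>0,\ x_0>0\}$ projects onto $\bH^n$, and $\sqrt Q$ is concave on it. Primes and dots denote derivatives along an affinely parametrized line in this cone. If $\bar x$ is the projection of the line to $\bH^n$, then differentiating $\bar x=e^{\phi_0}x$ gives
\begin{equation}\label{eqn-phi0}
\phi_0''=|\dot{\bar x}|^2+(\phi_0')^2,\qquad \nabla_{\dot{\bar x}}\dot{\bar x}=2\phi_0'\,\dot{\bar x}.
\end{equation}
So if a function $\psi$ on part of $\bH^n$ has gradient and Hessian bounded by $C$, then
\begin{equation}\label{eqn-tame}
|\psi''|\le 2C\phi_0''.
\end{equation}

Polyhedra in $\bH^n$ are convex and locally finite. A \emph{ridge} is a face of codimension two. If a polyhedron has dihedral angles at most $\pi/2$, then the following hold \cite{Vin85}.
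\begin{itemize}
\item A set of facets has a common point if and only if the Gram matrix of its normals is positive definite. The intersection is then a face whose codimension is the number of the facets.
\item The orthogonal projection of a point of the polyhedron to the hyperplane of a facet lies in that facet.
\end{itemize}

Suppose that a discrete group of isometries acts cocompactly on a closed subset of $\bH^n$ and permutes a locally finite family of closed subsets of it. Then the family has finitely many orbits, and the stabilizer of each member acts cocompactly on that member. We use this often.

Let $\mathcal O=\bZ[\sqrt2]$. The Galois conjugate of $\la\,,\ra$ is positive definite. So $\la\,,\ra$ is anisotropic over $\mathbb Q(\sqrt2)$, and its integral orthogonal group is a cocompact lattice. For an integer $p\ge3$, let $\Lambda$ be the principal congruence subgroup of level $p$ in the stabilizer of the future cone. It is torsion-free.

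\begin{theorem}[\cite{BHW}, see also \cite{HW}]\label{thm-sep}
Every quasiconvex subgroup of $\Lambda$ is an intersection of subgroups of finite index.
\end{theorem}

Consequently, given finitely many quasiconvex subgroups $H_j$ and subgroups $H_j'\subset H_j$ of finite index, some normal subgroup $\Lambda'\subset\Lambda$ of finite index satisfies $\Lambda'\cap H_j\subset H_j'$ for all $j$.

\subsection{Convex cones.}
An open convex cone $K\subset\bR^d$ containing no line has a smooth positive \emph{characteristic function} $\varphi_K$ with the following properties \cite{Vin63}.
\begin{itemize}
\item $\varphi_{AK}(Ax)=|\det A|^{-1}\varphi_K(x)$ for every invertible linear map $A$.
\item $\varphi_K$ does not increase in the direction of a vector of $\overline K$.
\item The Hessian $g_K$ of $\log\varphi_K$ is a complete Riemannian metric.
\end{itemize}
The Hilbert volume of a set does not increase when the ambient domain is enlarged. For a product of convex domains in an affine chart, the volume density is at most a constant times the product of the densities, because the unit ball contains the unit balls of the factors.

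\section{The chambers and their labels}\label{sec-chamber}

Fix $k\ge1$ and $n\ge3k+1$. We first construct a polyhedron $P\subset\bH^n$ with cocompact stabilizer whose corners are modeled on $k$ copies of $A_3$. We then label its facets, and finally show that its stabilizer is large.

\subsection{The congruence chamber.}
For $1\le i\le k$ let
\[\Delta_i=\{\pm e_a\pm e_b\mid 3i-2\le a<b\le 3i\}.\]
These are mutually orthogonal root systems of type $A_3$. Put
\[\cR_i=\{v\in\mathcal O^{n+1}\mid \la v,v\ra=2,\ v\equiv\alpha \bmod p\ \text{ for some }\alpha\in\Delta_i\}.\]
We call $i$ the \emph{color} and $\alpha$ the \emph{residue} of $v$. The group $\Lambda$ preserves $\cR_i$ and the residues. The hyperplanes $v^\perp$, for $v\in\cR=\bigcup\cR_i$, form a locally finite family. The reflection in any one of them preserves every $\cR_i$. So the closed chambers cut out by $\cR$, or by one $\cR_i$, are Coxeter polyhedra. Let $v_F\in\cR$ denote the outward normal of a facet $F$.

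\begin{lemma}\label{lem-chamber}
For large $p$, each of these chambers has the following properties.
\begin{itemize}
\item[(i)] Two facets either meet at an angle $\pi/2$ or $\pi/3$, or lie in hyperplanes at distance at least $L_0$, the constant of Lemma \ref{lem-poly}.
\item[(ii)] Adjacent facets of different colors are orthogonal.
\item[(iii)] Pairwise adjacent facets have a common point. At most three of them have the same color, and three of the same color make the angles $\pi/3,\pi/3,\pi/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $v,v'\in\cR$ have residues $\alpha,\alpha'$. The number $\delta=\la v,v'\ra-\la\alpha,\alpha'\ra$ lies in $p\mathcal O$, and its Galois conjugate has absolute value at most $4$. Hence
\begin{equation}\label{eqn-gap}
\la v,v'\ra=\la\alpha,\alpha'\ra\quad\text{or}\quad|\la v,v'\ra|\ge p^2/4-2 .
\end{equation}
In the second case the hyperplanes are far apart.

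Take a finite set of facets for which the first case always holds. Its Gram matrix is that of the residues. It is thus positive semidefinite and integral, with non-positive entries off the diagonal. If it were singular, it would have a non-negative rational null vector. The corresponding combination of the $v_F$ would be isotropic, hence zero. This is impossible, since every $v_F$ has negative product with an interior point of the chamber. So the matrix is positive definite and the residues are independent. Three independent roots of $A_3$ with non-positive products form a simple system, and all the claims follow.
\end{proof}

We fix such a $p$, with $p\ge5$. Let $W$ be the orthogonal complement of all the $\Delta_i$, and let $E_0\cong\bH^{n-3k}$ be the corresponding subspace of $\bH^n$. Suppose that $v\in\cR$ has residue $\alpha$ and that $v^\perp$ meets $E_0$. By \eqref{eqn-gap}, $v-\alpha$ lies in $W$. It is then isotropic, so $v=\alpha$. We can therefore choose a chamber $P$ of $\cR$ that has $E_0$ as a face, lying in three facets of each color.

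A \emph{face of color $i$} is a non-empty intersection of facets of color $i$. If it has codimension three, we call it a \emph{vertex face}. Among the three facets through a vertex face, the \emph{middle} one is the facet that meets both others at the angle $\pi/3$.

\subsection{The labels.}
A facet can be the middle one at some vertex faces and not at others. The gluing has to allow for this, and the next proposition provides the data it needs.

\begin{proposition}\label{prop-label}
There are a subgroup $G$ of finite index in the stabilizer of $P$ in $\Lambda$, and a $G$-invariant map $\rho$ from the facets of $P$ to $\bZ/8$, such that adjacent facets $F,F'$ of the same color satisfy
\[\rho(F')-\rho(F)=\begin{cases}\pm3&\text{if their angle is }\pi/3,\\ \pm2&\text{if their angle is }\pi/2.\end{cases}\]
We can arrange that the $k$ middle facets through $E_0$ have odd labels.
\end{proposition}

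\begin{proof}
The colors can be treated separately. Let $P_i\supset P$ be the chamber of $\cR_i$. It suffices to label the facets of $P_i$, invariantly under a subgroup of finite index in its stabilizer.

Let $F$ be a facet of $P_i$. As a polyhedron in its own hyperplane, $F$ has the dihedral angles $\arccos(1/3)$ and $\arccos(1/\sqrt3)$. So Lemma \ref{lem-poly} applies to $F$. The adjacency graph of the ridges lying in $F$ has no triangles, by Lemma \ref{lem-chamber}(iii), and is therefore a forest. On each component $C$ of $\partial F$ there are thus exactly two ways to give signs to the ridges so that adjacent ridges have opposite signs. The stabilizer of $(F,C)$ is quasiconvex, and there are finitely many orbits of such pairs. By Theorem \ref{thm-sep}, we may pass to a subgroup of finite index in which these stabilizers preserve the signs. This gives an invariant choice of signs $\eps(F,F')=\pm1$, for ordered pairs of adjacent facets, such that
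\begin{equation}\label{eqn-signs}
\eps(F,F')=-\eps(F,F'')\quad\text{if }F,F',F''\text{ are pairwise adjacent.}
\end{equation}

Put $d(F,F')=3$ or $2$ according as the angle is $\pi/3$ or $\pi/2$. Consider maps $(\rho,\eta)$ from facets to $\bZ/8\times\{\pm1\}$ such that, for adjacent $F,F'$ and $\theta(F,F')=\eta(F)\eps(F,F')$,
\[\theta(F',F)=-\theta(F,F'),\qquad \rho(F')=\rho(F)+\theta(F,F')\,d(F,F').\]
These rules transport the value at $F$ to a value at $F'$, and the reverse transport is the inverse. Going around a triangle of facets, $\theta$ is constant by \eqref{eqn-signs}. So $\eta$ returns to its initial value, and $\rho$ changes by $\pm(3+3+2)=0$. By Lemma \ref{lem-poly}, every cycle of facets of $P_i$ can be cut into triangles. Hence there are exactly $16$ solutions on each component of $\partial P_i$.

The stabilizer of such a component is quasiconvex and permutes the $16$ solutions. By Theorem \ref{thm-sep} again, we may pass to a subgroup of finite index in which these stabilizers fix them. Now choose one solution for each orbit of components. For the last statement, add $1$ to $\rho$ if necessary.
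\end{proof}

We say that a vertex face has \emph{type I} if its middle facet has an odd label, and \emph{type II} otherwise. We write $G_E$ for the stabilizer in $G$ of a face $E$. It acts cocompactly on $E$. It fixes the normals of the facets through $E$, because these have distinct residues.

\begin{lemma}\label{lem-dense}
Let $E\supsetneq E_0$ be a face of $P$, or $P$ itself, and let $U\subset V$ be its span. Then the Zariski closure of $G_E$ contains the identity component of $\SO(U)$.
\end{lemma}

\begin{proof}
Let $E'\subset E$ be a face that has $E_0$ as a facet. Each facet of $E'$ lies in $3k$ facets of $P$. By Lemma \ref{lem-chamber} it meets no further facet of $P$, so it is a complete subspace of dimension $n-3k\ge1$, at positive distance from the other facets of $E'$. Since $G_{E'}$ is cocompact, $E'$ is not a half-space and has a second facet. The ideal points of these two facets span the same subspace of $V$ as $E'$ does.

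The faces $E'$ together span $U$. So the limit set of $G_E$, which is the ideal boundary of $E$, spans $U$ and has more than two points. Thus $G_E$ is non-elementary and preserves no proper totally geodesic subspace of the hyperbolic space of $U$. Such a group is Zariski dense; see \cite{CG}.
\end{proof}

\section{The gluing and the links}\label{sec-glue}

We now glue $8^k$ copies of $P/G$. We check that the ridges close up, determine the links of the vertex faces, and define the manifold $M$.

\subsection{The gluing.}
Identify $j\in\bZ/8$ with the unit vector of the plane at the angle $j\pi/4$. The reflections $r_j(x)=2j+4-x$ generate a dihedral group $B$ of order eight. Put
\[\sigma=2+\sqrt3,\qquad\lambda=\sigma^2=7+4\sqrt3.\]
The two identities that make the construction work are
\begin{equation}\label{eqn-numbers}
\sigma=\frac{3\lambda-1}{\lambda-3},\qquad \lambda+\lambda^{-1}=14.
\end{equation}
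Define $b:\bZ/8\to\bR_+$ by
\[b(0)=\sigma,\quad b(\pm1)=\lambda,\quad b(\pm2)=1,\quad b(\pm3)=\lambda^{-1},\quad b(4)=\sigma^{-1}.\]
Then $b(-j)=b(j)$ and $b(j+4)=b(j)^{-1}$.

Take one copy of the cone over $P$ for each $s=(s_1,\dots,s_k)\in B^k$. For a facet $F$ of color $i$, let $r_F$ be $r_{\rho(F)}$ in the $i$-th factor. Glue the copy $s$ to the copy $sr_F$ along $F$ by the identity. Delete the vertex faces and divide by $G$. We call the result $\bM_0$, and we call the copies \emph{pieces}.

The \emph{factor} for crossing $F$ out of the piece $s$ is $\beta=b(s_i\rho(F))$. In the chart in which the piece $s$ is the cone over $P$, we place its neighbor across $F$ by the linear map
\[T_F(\beta)\,x=x-(1+\beta)\la x,n_F\ra\,n_F,\qquad n_F=v_F/\sqrt2.\]
The factor for crossing back is $\beta^{-1}$, and $T_F(\beta^{-1})=T_F(\beta)^{-1}$. So these charts are compatible.

\begin{lemma}\label{lem-ridge}
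Around each ridge the holonomy is trivial, and the pieces cover the normal plane exactly once.
\end{lemma}

\begin{proof}
At a right-angled ridge there are four pieces. Crossing one of the two facets does not change the factor of the other. The two maps $T_F$ commute, and the pieces fill the four quadrants.

At a ridge of angle $\pi/3$ the two labels differ by $3$. Since $r_j(j\pm3)=j\pm1$, there are eight pieces, and the successive crossings have the factors $b(j)$ for consecutive values of $j$. In cyclic order the factors are
\[\lambda,\ \sigma,\ \lambda,\ 1,\ \lambda^{-1},\ \sigma^{-1},\ \lambda^{-1},\ 1.\]
In the normal plane, attach to each piece its orthonormal frame whose first vector lies along the entering ray and whose second vector points into the piece. The next frame is obtained by right multiplication by $RD_\beta$, where $R$ is the rotation by $\pi/3$ and $D_\beta=\operatorname{diag}(1,\beta)$. For $\ell>0$ we have
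\[A=RD_\ell R=\frac14\begin{pmatrix}1-3\ell&-\sqrt3(1+\ell)\\ \sqrt3(1+\ell)&\ell-3\end{pmatrix}.\]
If $m=(3\ell-1)/(\ell-3)$, then multiplication gives $AD_mA=-\ell\operatorname{diag}(m,1)$. By \eqref{eqn-numbers} this applies to $(\ell,m)=(\lambda,\sigma)$ and to $(\lambda^{-1},\sigma^{-1})$. The two resulting matrices are inverse to each other, so the holonomy is trivial.

The three interior rays of each group of four pieces are spanned by the first columns of $R$, $A$ and $AD_mR$. Their second coordinates are $\sqrt3/2$, $\sqrt3(1+\ell)/4$ and $\sqrt3\ell/2$, which are positive. So each group of four pieces fills exactly a half-plane.
\end{proof}

Near a face that lies in no vertex face, the gluing is a product of the pictures of Lemma \ref{lem-ridge} and of single crossings, in orthogonal subspaces. So $\bM_0$ is an affine manifold, and $\bM_0/\bR_+$ is a real projective manifold. The functions $Q$ on the pieces define a function on $\bM_0$, which we again call $Q$. It is of class $C^1$, because $Q\circ T_F(\beta)^{-1}-Q$ is a multiple of $\la\cdot,n_F\ra^2$.

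\subsection{The links of the vertex faces.}
Let $E$ be a vertex face. Let $n_1,n_2,n_3$ be the unit outward normals of the facets through $E$, with $n_2$ the middle one. They span a Euclidean $3$-space, in which $P$ determines a triangular cone. Gluing eight copies of this cone as above, and deleting the origin, gives an affine $3$-manifold $L$.

The three labels are the outward normals of a plane triangle with angles $\pi/4,\pi/4,\pi/2$, whose hypotenuse corresponds to $n_2$. The reflections in its sides tile the plane. The linear part maps this reflection group onto $B$, with kernel a lattice $\bZ^2$. Hence the cones of the universal cover $\tilde L$ correspond to the tiles, and $L=\tilde L/\bZ^2$. The factor for crossing an edge of the tiling in the normal direction $j$ is $b(j)$.

Let $f$ be the function on $\tilde L$ given by $\la x,x\ra$ on each cone. It is $C^1$, and $\sqrt f$ is locally convex. We write $\asymp$ when the ratio of two functions lies between two positive constants.

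\begin{proposition}[The two links]\label{prop-link}
The developing map of $\tilde L$ is injective. In suitable linear coordinates the following hold.
\begin{itemize}
\item[(I)] If $E$ has type I, then $\tilde L=\{(t,u,\xi)\mid\xi>0\}$ and
\[f\asymp e^{-H},\qquad H=\kappa\,\frac{t\xi-u^2/2}{\xi^2}-2\log\xi,\qquad\kappa>0.\]
The group $\bZ^2$ is generated by
\[(t,u,\xi)\mapsto(t+2u+2\xi,\ u+2\xi,\ \xi)\quad\text{and}\quad \zeta:(t,u,\xi)\mapsto\nu\,(t+\tau\xi,\ u,\ \xi),\]
where $\kappa\tau=2\log\nu\ne0$.
\item[(II)] If $E$ has type II, then $\tilde L=\{x_+,x_-,x_3>0\}$ and
\[f\asymp x_3^{2+2a}(x_+x_-)^{-a},\qquad a\ge0.\]
The group $\bZ^2$ acts by positive diagonal matrices, and it is cocompact on the quadrant $\{x_\pm>0,\ x_3=0\}$.
\end{itemize}
\end{proposition}

\begin{proof}
Call a line of the tiling a \emph{mirror} if its normals are $\pm2$. The mirrors consist of legs in type I and of hypotenuses in type II. The reflection in a mirror preserves all the factors, since $b(-j)=b(j)$. It therefore induces an automorphism of $\tilde L$ that preserves $f$. The factor across a mirror is $1$, so the holonomy of this automorphism is the orthogonal reflection of any adjacent cone.

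Let $\Sigma$ be the strip between two consecutive mirrors. Write the two reflections as $R_j=1-2v_j\otimes\xi_j$, where $\xi_j(v_j)=1$ and $\xi_j\ge0$ on $\Sigma$ near the $j$-th mirror. Let $\zeta\in\bZ^2$ generate the translations in $\bZ^2$ along $\Sigma$.

\emph{Step 1: the two reflections.}
In type I, take a tile with the leg $n_1$ on the first mirror. Its neighbor across the hypotenuse has the leg $n_3$ on the second mirror, and the factor is $\beta=\lambda^{\pm1}$. So we may take $v_1=-n_1$, $\xi_1=-\la n_1,\cdot\ra$ and
\[v_2=-n_3-\tfrac12(1+\beta)n_2,\qquad\xi_2=-\la n_3+\tfrac12(1+\beta^{-1})n_2,\cdot\ra.\]
Then $\xi_1(v_2)=-(1+\beta)/4$ and $\xi_2(v_1)=-(1+\beta^{-1})/4$. Their product is $1$, by \eqref{eqn-numbers}. The vectors $v_1,v_2$ are independent, and so are the forms $\xi_1,\xi_2$.

In type II, take a tile with its hypotenuse on the first mirror. Crossing both legs leads to a tile with its hypotenuse on the second mirror, and the two factors are $\lambda$ and $\lambda^{-1}$. The same computation gives
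\[\xi_1(v_2)=\xi_2(v_1)=1-\tfrac14(1+\lambda)-\tfrac14(1+\lambda^{-1})=-3.\]

\emph{Step 2: the strip develops injectively.}
We claim that $\xi_1>0$ at every vertex of $\Sigma$ off the first mirror, and likewise for $\xi_2$. This is clear at the vertex opposite to an edge lying on the first mirror. Note also that two straight lines cross at a $4$-valent vertex and that the legs have length less than $\pi/2$. So a $4$-valent vertex is a positive combination of its two neighbors on either line.

In type I, the $8$-valent vertices on the second mirror are opposite to edges on the first, and the $4$-valent ones lie between them. In type II, the $4$-valent vertices are opposite to edges on the first mirror. Each vertex on the second mirror is joined, through one of these, to a vertex where $\xi_1=0$. The claim follows in both cases.

Thus $\xi=\xi_1+\xi_2$ is positive on $\Sigma$. The holonomy of $\zeta$ commutes with $R_1$ and $R_2$, and $\xi_1(v_2)\neq0$. It therefore multiplies $v_1,v_2,\xi_1,\xi_2$ by one number $\nu>0$. So $\xi_1/\xi$ is a submersion from the compact annulus $\Sigma/\zeta$ onto $[0,1]$, and the boundary circles are the fibers over $0$ and $1$. It is a fibration by circles. Each fiber in $\Sigma$ is then a line, which develops injectively onto an open interval of an affine line in the chart $\xi=1$. This interval is invariant under $\zeta$, and $\zeta$ acts on it freely and cocompactly.

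\emph{Step 3: type I.}
Rescale so that $\xi_1(v_2)=\xi_2(v_1)=-1$. Put $u=\xi_1$, and choose the coordinate $t$ with $t(v_1)=0$ and $t(v_2)=-1$. Then
\[R_1(t,u,\xi)=(t,-u,\xi),\qquad R_2(t,u,\xi)=(t+2\xi-2u,\ 2\xi-u,\ \xi).\]
The map $\zeta-\nu$ kills $v_1$ and $v_2$, and its image lies in $\ker\xi_1\cap\ker\xi_2$. So $\zeta$ has the stated form, and it translates each fiber. Hence $\tau\ne0$, and $\Sigma$ develops onto the whole strip $0\le u\le1$ of the chart $\xi=1$. The images of this strip under $\la R_1,R_2\ra$ tile the chart. The lattice is generated by $R_2R_1$ and $\zeta$.

Put $\kappa=2\tau^{-1}\log\nu$. Then $e^{-H}$ is invariant and homogeneous of degree two, so $f\asymp e^{-H}$ by cocompactness. If $\kappa<0$, the positive convex function $f$ tends to $0$ at both ends of the line $\{t=0,\ \xi=1\}$, which is impossible. If $\kappa=0$, then $f$ is bounded and convex on the plane $\xi=1$, hence constant. This is also impossible, since $f$ is positive definite on each cone. So $\kappa>0$.

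\emph{Step 4: type II.}
Now the space is the direct sum of the span of $v_1,v_2$ and the line $\ker\xi_1\cap\ker\xi_2$. Let $x_3$ be a coordinate on this line. On the span, $R_1$ and $R_2$ generate an infinite dihedral group that preserves a form $x_+x_-$. The images of the sector $\{\xi_1,\xi_2\ge0\}$ tile the quadrant $\{x_\pm>0\}$. We have $\zeta=\operatorname{diag}(\nu,\nu,\nu')$, where $0<\nu'\ne\nu$ by Step 2. So each fiber develops onto a half-line, and we may assume that $x_3>0$ on it. This identifies $\tilde L$. The lattice is diagonal, because it commutes with $R_2R_1$.

There is a unique $a\in\bR$ such that $x_3^{2+2a}(x_+x_-)^{-a}$ is invariant under $\zeta$, and $f$ is comparable to this function. If $a<0$, then $f$ tends to $0$ at both ends of the segment $\{x_++x_-=1,\ x_3=1\}$, which is impossible. So $a\ge0$. Finally $\nu\ne1$, since otherwise invariance would give $\nu'=1=\nu$. Hence the action on the quadrant is cocompact.
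\end{proof}

\subsection{The manifold $M$.}
Let $o\in P$. Let $V_i$ be the span of the normals of the facets of color $i$ through $o$, and let $W_o$ be the orthogonal complement of $V_1\oplus\dots\oplus V_k$. The gluing maps of color $i$ at $o$ act only on $V_i$. So near $o$, the manifold $\bM_0$ has the \emph{local model}
\begin{equation}\label{eqn-local}
\{(w,x_1,\dots,x_k)\in W_o\times L_1\times\dots\times L_k\},\qquad Q=Q(w)-\sum_i f_i(x_i).
\end{equation}
Here $w$ lies in a conical neighborhood of $o$, and each $f_i(x_i)/Q(w)$ is small. The factor $L_i$ is a vector space if $\dim V_i\le2$, and it is a link $\tilde L/\bZ^2$ if $\dim V_i=3$. On each of its cones, $f_i$ is the Euclidean square norm.

In the same way, near any face $E$ of color $i$, the normal component $x_E$ is defined along the whole of $E$. If $d_E$ is the hyperbolic distance to $E$ inside a piece, then
\begin{equation}\label{eqn-dist}
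f(x_E)/Q=\sinh^2d_E.
\end{equation}

At each vertex face of type II we enlarge the factor $\{x_\pm>0,\ x_3>0\}/\bZ^2$ by adding the \emph{wall} $\{x_3=0\}$. This gives a manifold with corners whose walls have colors. Take $2^k$ copies of it, indexed by $(\bZ/2)^k$. Glue two copies that differ in the $i$-th place along their walls of color $i$, using the reflection $x_3\mapsto-x_3$ for charts. Let $\bM$ be a connected component of the result, and put
\[M=\bM/\bR_+.\]
This is a real projective $n$-manifold. It has the local models \eqref{eqn-local}, in which each factor of type II is now $\{x_\pm>0\}/\bZ^2$.

We extend $f$ to this doubled factor as an even function of $x_3$ that vanishes on the wall. By Proposition \ref{prop-link}(II), the extension is $C^1$ and has a convex square root. So $Q$ is a positive $C^1$ function on $\bM$. By the same proposition, the walls are compact in $M$ apart from their approach to vertex faces of type I. Thus $M$ becomes compact if we put back the vertex faces of type I.

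For a vertex face $E$, let $\hat L$ be the half-space $\tilde L$ in type I and the wedge $\{x_\pm>0\}$ in type II. Put
\[K=\{(x,z)\in\hat L\times\bR\mid \sqrt{f(x)}<z\}.\]
This is an open convex cone in $\bR^4$, and $(0,1)\in\overline K$. It contains no line. Indeed, $z$ and $\xi$, or $z$ and $x_\pm$, are constant on any line in $K$, and the estimates for $f$ then force the other coordinates to be constant.

\section{The proper convexity}\label{sec-convex}

The function $\phi_0=-\frac12\log Q$ is locally convex on $\bM$. However, the metric it defines is incomplete at the faces of type I and degenerate on the walls. We correct it with the characteristic function of $K$. That function is invariant only up to a determinant, so the correction has to be spread over the whole manifold.

\begin{proposition}\label{prop-convex}
The manifold $M$ is properly convex.
\end{proposition}

\begin{proof}
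We work on the universal cover of $\bM$ and verify the hypotheses of Lemma \ref{lem-Koszul}.

\emph{Step 1: local corrections.}
Fix a color $i$. Assign a real number $h_i(c)$ to each piece $c$, so that $h_i$ changes by $-\log\beta$ when we cross a facet of color $i$ with factor $\beta$, and does not change across other facets or across walls. This is possible because the factors of each color multiply to $1$ around every ridge, and because the doubling identifies the pieces on the two sides of a wall. Deck transformations change $h_i$ by constants.

Let $E$ be $P$ itself or a face of color $i$ and codimension at most two. On a piece $c$, let $\psi_E$ be the average of $h_i$ over the finitely many pieces reached from $c$ by crossing facets that contain $E$.

Let $E$ be a vertex face of color $i$. Near $E$ put $Q_E=Q+f(x_E)$ and $y_E=(x_E,\sqrt{Q_E})\in K$. In the chart of a piece $c$, define
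\[\psi_E=\log\varphi_K(y_E)-4\phi_0+h_i(c).\]
This function is homogeneous of degree zero. It does not depend on $c$, because $|\det T_F(\beta)|=\beta$ and $\varphi_K$ transforms by the determinant.

The function $\sqrt{Q_E}$ is $C^1$ and concave on each piece, and $\varphi_K$ does not increase in the direction $(0,1)$. Hence
\begin{equation}\label{eqn-near}
\psi_E''\ge g_K(\dot y_E,\dot y_E)-4\phi_0''
\end{equation}
along lines in each piece.

\emph{Step 2: patching.}
Choose a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Choose radii $r_1\ll r_2\ll r_3\ll1$. For the faces $E$ of color $i$ and codimension $d=3,2,1$, in this order, put
\[\chi_E=\chi(d_E/r_d)\Big(1-\sum_{\operatorname{codim}E'>d}\chi_{E'}\Big),\]
where $E'$ runs over the faces of color $i$. Let $\chi_P=1-\sum_E\chi_E$. For suitable radii this is a $G$-invariant partition of unity on $P$, and $\chi_E$ vanishes near each facet of color $i$ that does not contain $E$. By \eqref{eqn-dist},
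\[\psi_i=\sum_E\chi_E\psi_E\]
is a $C^1$ function on the universal cover. Deck transformations change it by constants.

Let $N_i$ be the set where $d_E\le r_3/2$ for some vertex face $E$ of color $i$. On $N_i$ we have $\psi_i=\psi_E$. Outside $N_i$, the function $\psi_i$ is smooth on each closed piece. Its hyperbolic gradient and Hessian are uniformly bounded there, since $P/G$ is compact and $B^k$ is finite. By \eqref{eqn-tame}, $|\psi_i''|\le C\phi_0''$ outside $N_i$.

Put $\Phi=\phi_0+\eps\sum_i\psi_i$, with $\eps>0$ small. Then $\Phi$ is $C^1$ and satisfies $\Phi(rx)=\Phi(x)-\log r$. By \eqref{eqn-near}, in each piece
\begin{equation}\label{eqn-hess}
\Phi''\ge\tfrac12\phi_0''+\eps\sum_{i:\,x\in N_i}g_K(\dot y_i,\dot y_i),
\end{equation}
where $y_i$ is the map $y_E$ for the nearby vertex face of color $i$.

\emph{Step 3: a complete metric.}
The right side of \eqref{eqn-hess} is locally bounded below on $\bM$ by a positive definite form. Away from the walls this holds because the pieces are locally finite. Near a wall we use \eqref{eqn-local}. By \eqref{eqn-phi0}, the term $\phi_0''$ controls $\dot w$ and those $\dot x_i$ for which $x_i$ is not on a wall. The terms $g_K$ control the remaining $\dot x_i$.

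So there is a continuous Riemannian metric $g_1$ on $\bM$ below the right side of \eqref{eqn-hess}. Put
\[g=\tfrac13\Big(g_1+\tfrac12\,d\phi_0^2+\eps\sum_i\chi_i\;y_i^*g_K\Big),\]
where $\chi_i$ is $\chi(2d_E/r_3)$ near the vertex faces $E$ of color $i$ and is zero elsewhere. Then $\Phi''\ge g$ in each piece.

A path of finite $g$-length keeps $\phi_0$ bounded. It cannot approach a face of type I. For if it did, $f(x_E)/Q_E$ would tend to $0$, so $y_E$ would leave every compact subset of $K/\bZ^2$, and $g_K$ is complete. Hence $g$ is complete.

Finally, a generic line meets the walls in a discrete set and crosses the pieces in a locally finite way elsewhere. Since $\Phi$ is $C^1$, the inequality $\Phi''\ge g$ holds on such a line in the sense of distributions. By continuity it holds on every line. Lemma \ref{lem-Koszul} now applies.
\end{proof}

We write $M=\Omega/\Gamma$ from now on.

\section{The volume and the ends}\label{sec-ends}

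We show that $M$ has finite volume and is tame. We then read off the end holonomy groups.

\begin{proposition}\label{prop-volume}
The manifold $M$ has finite volume.
\end{proposition}

\begin{proof}
For a link of type I, put $\cD_c=\{x\in\tilde L\mid H(x)>c\}$. We first show that $\cD_{c+1}/\bZ^2$ has finite volume for the Hilbert metric of $\cD_c$. In the projective coordinates $t'=t/\xi$, $u'=u/\xi$, $w'=1/\xi$ we have
\[H=\kappa(t'-u'^2/2)+2\log w'.\]
So $\cD_c$ is properly convex. The affine maps
\[(t',u',w')\mapsto(t'+su'+s^2/2-2\kappa^{-1}r,\ u'+s,\ e^rw'),\qquad s,r\in\bR,\]
act transitively on each level set of $H$, and they preserve the measure $dH\,du'\,dw'/w'$. They contain $\bZ^2$ as a lattice.

At the point with $u'=0$, $w'=1$ and $H=c+h$, where $h\ge1$, the three coordinate vectors have Hilbert norms $O(h^{-1})$, $O(h^{-1/2})$ and $O(1)$. So the volume density is $O(h^{-3/2})$, which is integrable over $h\ge1$.

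Now take a local model \eqref{eqn-local}, and let $J$ be the set of its factors of type I. Let $O$ be a small bounded convex open set in an affine hyperplane, transverse to the rays, in the product of $W_o$ and the other factors. Since $f\asymp e^{-H}$, for large $c$ the convex set $O\times\prod_J\cD_c$ lies in a lift of the local model. It therefore embeds in $\Omega$. If $O'$ has compact closure in $O$, then the estimate for products in Section \ref{sec-prelim} shows that the image of $O'\times\prod_J\cD_{c+1}$ in $M$ has finite volume. Finitely many such images cover $M$, because $M$ becomes compact when the faces of type I are put back.
\end{proof}

\begin{lemma}\label{lem-tame}
The manifold $M$ is tame. Its ends correspond to the components of a small deleted neighborhood of the union of the faces of type I.
\end{lemma}

\begin{proof}
Let $\Theta$ be the minimum of the functions $f(x_E)/Q$ over the nearby faces $E$ of type I. The complement of $\{\Theta<\delta\}$ is compact. The flow that contracts the coordinate $x_E$ decreases $f(x_E)$ at a fixed exponential rate and increases $Q$. It does not change the normal coordinates of the other colors. Multiply these vector fields by $\chi_E$ and add them. For small $\delta$, the resulting flow identifies $\{\Theta\le\delta\}$ with $\{\Theta=\delta\}\times[0,\infty)$.
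\end{proof}

\begin{lemma}\label{lem-max}
Let $E$ be a face of type I, and extend $\zeta$ to $V$ by the identity on the span of $E$. Suppose that the Zariski closure of a subgroup of $\PGL(n+1,\bR)$ contains $\zeta$ and the identity component of $\SO(V)$. Then the subgroup is Zariski dense.
\end{lemma}

\begin{proof}
The Lie algebra $\mathfrak{so}(n,1)$ is a maximal subalgebra of $\mathfrak{sl}(n+1,\bR)$. So if the subgroup is not Zariski dense, $\zeta$ normalizes $\mathfrak{so}(n,1)$ and is a scalar multiple of a Lorentz transformation. The eigenvalues of such a map have either one modulus or three. But $\zeta$ has exactly the two eigenvalues $1$ and $\nu\ne1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-A}]
Take $k=1$ and $n\ge5$. The manifold $M$ is properly convex, of finite volume and tame, by Propositions \ref{prop-convex} and \ref{prop-volume} and Lemma \ref{lem-tame}. It is not compact, because $E_0$ has type I. In the chart of a piece, $\Gamma$ contains $G$ and $\zeta$. So $\Gamma$ is Zariski dense by Lemmas \ref{lem-dense} and \ref{lem-max}.

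Each end comes from a face $E$ of type I. Since $k=1$, this face is a complete copy of $\bH^{n-3}$, and $N=E/G_E$ is a closed hyperbolic manifold. Let $C$ be the cone over $E$. A neighborhood of the end is the quotient of
\[\{(x,w)\in\tilde L\times C\mid f(x)<\delta\,Q(w)\}\]
by $\bZ^2\times G_E$ and by scalars. This group acts faithfully, with $\bZ^2$ acting on $x$ and $G_E$ acting on $w$.

In the chart $\xi=1$, Proposition \ref{prop-link}(I) gives
\[f(x)/Q(w)\asymp\exp\big(-\kappa(t-u^2/2)-\log Q(w)\big).\]
So the invariant sets $\{\kappa(t-u^2/2)+\log Q(w)>c\}$, for large $c$, cover a basis of neighborhoods of the end. After a translation in $t$, each is the domain \eqref{eqn-model}.

This domain is foliated by the rays in the direction of increasing $t$, which end at a common fixed point. The space of these rays is $\bR\times C$. It is neither properly convex nor a complete affine space, so the end is NPCC. Its quotient by $\bZ^2\times G_E$ is $N\times T^2$.
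\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-B}]
Take $k\ge2$. As before, $M$ is properly convex, of finite volume and tame. Let $E_1,\dots,E_k$ be the vertex faces of $P$ that contain $E_0$. They all have type I, by Proposition \ref{prop-label}. Inside one piece, a small deleted neighborhood of their union is connected, so it lies in a single end of $M$. Let $\Gamma'$ be the holonomy group of this end, in the chart of that piece.

The local model along $E_0$ shows that $\Gamma'$ contains $G_{E_0}\times(\bZ^2)^k$, and $N=E_0/G_{E_0}$ is a closed hyperbolic manifold.

The group $\Gamma'$ also contains $G_{E_1}$ and $G_{E_2}$, which are represented by loops in the interior of the piece close to $E_1$ and $E_2$. The span of $E_i$ is $\Delta_i^\perp$. By Lemma \ref{lem-dense}, the Lie algebra of the Zariski closure of $\Gamma'$ contains $\mathfrak{so}(\Delta_1^\perp)$ and $\mathfrak{so}(\Delta_2^\perp)$. These two algebras generate $\mathfrak{so}(V)$. Indeed, let $w\in W$ be non-isotropic and let $\alpha_i\in\Delta_i$. Then the bracket of $w\wedge\alpha_1$ and $w\wedge\alpha_2$ is a non-zero multiple of $\alpha_1\wedge\alpha_2$.

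By Lemma \ref{lem-max}, $\Gamma'$ is Zariski dense. It fixes no point and preserves no hyperplane, so the end is neither radial nor totally geodesic.
\end{proof}

\appendix

\section{Polyhedra with distant facets}\label{app-poly}

This is a standard local-to-global argument, in the form used in Section \ref{sec-chamber}.

\begin{lemma}\label{lem-poly}
There is a constant $L_0$ with the following property. Let $\Pi\subset\bH^d$ be a polyhedron with dihedral angles in $[\pi/4,\pi/2]$. Suppose that the hyperplanes of any two non-adjacent facets are at distance at least $L_0$. Then
\begin{itemize}
\item every cycle of length at least four in the adjacency graph of the facets has a chord, and
\item every component of $\partial\Pi$ is quasiconvex.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $L_0$ so that every broken geodesic in hyperbolic space with segments of length at least $L_0$ and angles at least $\pi/4$ is a quasi-geodesic with universal constants.

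Let $(F_j)$ be a cycle of length at least four without a chord, and let $H_j$ be the hyperplane of $F_j$. Choose points $z_j\in H_{j-1}\cap H_j$ that minimize the length of the closed broken geodesic through them. A minimum exists because $H_{j-1}$ and $H_{j+1}$ are at positive distance. The segment $[z_j,z_{j+1}]$ lies in $H_j$ and joins $H_{j-1}$ to $H_{j+1}$, so its length is at least $L_0$.

By minimality, the two unit vectors at $z_j$ that point along the segments have opposite components along $H_{j-1}\cap H_j$. Their normal components lie in $H_{j-1}$ and $H_j$, and so make an angle of at least $\pi/4$. The angle at $z_j$ is therefore at least $\pi/4$. Repeating the closed path gives a bounded bi-infinite quasi-geodesic, a contradiction.

Now let $x$ and $y$ lie in one component of $\partial\Pi$. Take a shortest path of facets $F_0\ni x,\dots,F_r\ni y$, and minimize the length of $x,z_1,\dots,z_r,y$ in the same way. The part from $z_1$ to $z_r$ is a quasi-geodesic with universal constants. So $[x,y]$ lies in a uniform neighborhood of $\bigcup H_j$. Since $[x,y]\subset\Pi$ and points of $\Pi$ project to $H_j$ inside $F_j$, it lies in the same neighborhood of $\bigcup F_j$.
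\end{proof}

\section{A form of Koszul's convexity criterion}\label{app-Koszul}

For smooth functions this criterion is due to Koszul \cite{Kos} and to Shima and Yagi \cite{SY}; see also \cite{CLT2}. We need it for $C^1$ functions, so we include the proof.

\begin{lemma}\label{lem-Koszul}
Let $\bM$ be the affine cone over a connected real projective manifold $M$, and let $g$ be a complete continuous Riemannian metric on $\bM$. Suppose that a $C^1$ function $\Phi$ on the universal cover of $\bM$ satisfies
\begin{itemize}
\item $\Phi(rx)=\Phi(x)-\log r$ for $r>0$, and
\item $\Phi''\ge g(\dot x,\dot x)$ along every line, in the sense of distributions.
\end{itemize}
Then $M$ is properly convex.
\end{lemma}

\begin{proof}
Let $[a,b]$ and $[b,c]$ be segments in the universal cover, and let $c_s$, $s\in[0,1]$, run along $[b,c]$. Starting from $[a,b]$, we try to deform the segment $[a,c_s]$ continuously. The set of $s$ that can be reached is open.

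Parametrize each of these segments by $[0,1]$. Their developed velocities are bounded, and their endpoints lie in a compact set. So $\Phi'(1)-\Phi'(0)$ is bounded by a constant $C$. By the Cauchy--Schwarz inequality, each segment has $g$-length at most $\sqrt C$. Completeness keeps the segments in a compact set, and so the set of $s$ that can be reached is also closed.

By induction along broken paths, any two points are joined by a segment. The developing map is therefore injective, and its image is an open convex cone. On this cone $e^{-\Phi}$ is homogeneous of degree one and has convex superlevel sets, so it is concave. A positive concave function is constant on every complete line. Since $\Phi$ is strictly convex on lines, the cone contains none.
\end{proof}

\end{document}
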